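\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\K{\mathcal{K}}
\def\G{\mathcal{G}}
\def\C{\mathcal{C}}
\def\N{\mathcal{N}}
\def\M{\mathcal{M}}
\def\ep{\varepsilon}
\def\Id{\mathrm{Id}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Complexity of row-action methods]
{The complexity of row-action methods for linear ill-posed problems under subquadratic memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine how far stochastic and adaptive methods can reduce the cost of solving a linear ill-posed system without storing its matrix. We allow any randomized method with $o(d^2)$ bits of memory, where $d$ is the number of unknowns. It may read exact rows as often as it likes and may choose each row in the light of what it has seen. For fixed condition number $\kappa$ and accuracy $\ep$, and large $d$, we prove that it needs $\Omega(d\sqrt\kappa\log(1/\ep))$ row evaluations on a Gaussian system. This matches the Chebyshev iteration and answers, for minimal norm solutions, a question of Sharan, Sidford and Valiant on random access to the data. It follows that order optimal regularization under a H\"older source condition of index $\nu$ requires the equivalent of $\delta^{-1/(2\nu+1)}$ sweeps through the equations, up to a constant factor, whatever step sizes or sampling rules are used.
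\end{abstract}

\maketitle

\section{\bf Introduction}

We are concerned with large linear systems
\begin{equation}\label{sys}
\la a_i,x\ra=y_i,\quad i=1,\dots,N,
\end{equation}
in $\RR^d$, written $Ax=y$, such as those obtained by discretizing a tomography problem or an integral equation of the first kind. The object of interest is the solution $x^\dag$ of minimal norm, and only data with $\|y^\delta-y\|\le\delta$ are available. If $\|A\|\le1$ and
\begin{equation}\label{sc}
x^\dag=(A^*A)^\nu\omega,\qquad \|\omega\|\le\rho,
\end{equation}
for some $\nu>0$, the best error that can be guaranteed independently of the dimension has the order $\rho^{1/(2\nu+1)}\delta^{2\nu/(2\nu+1)}$, see \cite{EHN}.

When $A$ is too large to be stored or factorized, one turns to methods that use one equation at a time and keep a few vectors. Jin and Chen \cite{JC} analyzed the stochastic variance reduced gradient (SVRG) method in this role. For $\nu=1/2$ they obtained the optimal order after $O(\delta^{-1})$ epochs, and they asked whether adaptive step sizes could reduce the number of iterations. The accuracy of stochastic regularization methods is by now well studied, see \cite{JPS,JZ,JZZ,J}. Their smallest possible cost is less well understood. Conjugate gradient and semi-iterative methods reach the optimal order in $O((\rho/\delta)^{1/(2\nu+1)})$ sweeps through the equations \cite{EHN,H}. Could adaptive step sizes, a greedy choice of equations, or a preconditioner built along the way do substantially better?

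To answer this we need a model that contains all such methods. A {\it row-action method with $S$ bits of memory and cost $K$} has states $\sigma_n\in\{0,1\}^S$, starts from a fixed $\sigma_0$, and performs
\begin{equation}\label{model}
i_n=\iota_n(\sigma_{n-1},\varpi),\qquad
\sigma_n=\varphi_n(\sigma_{n-1},a_{i_n},y^\delta_{i_n},\varpi),\qquad n=1,\dots,K.
\end{equation}
It returns $\hat x=\psi(\sigma_K,\varpi)$. Here $\varpi$ is a random seed independent of the system, and $\iota_n,\varphi_n,\psi$ are arbitrary measurable maps. Rows are read exactly, and computation is free. In finite precision, SVRG, its accelerated versions, all Kaczmarz variants and the conjugate gradient method have this form, with $S$ nearly linear in $N+d$. The known lower bounds do not apply to (\ref{model}), for the following reasons.

\begin{enumerate}[leftmargin=0.8cm]
\item[$\bullet$] The bounds in \cite{DEM,N,Sh,WS} concern oracles that return a matrix-vector product or a gradient. So do the memory-dependent bounds for convex optimization in \cite{MSSV,MNS}. One step of (\ref{model}) reveals an equation completely, and $N$ steps reveal the whole problem.

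\item[$\bullet$] The memory bounds for regression in \cite{DKS,OA,SSV} concern a stream in which each equation is seen once. For example, \cite{OA} shows that $\Omega(d\log(1/\ep))$ fresh isotropic Gaussian equations are needed with $o(d^2)$ bits. In (\ref{model}) the method decides what to read and may return to an equation.

\item[$\bullet$] The classical time-space tradeoffs for linear algebra \cite{Ab} allow random access, but they are informative only when the memory is too small to hold the solution.
\end{enumerate}

Sharan, Sidford and Valiant \cite[Section 1.1]{SSV} singled out this setting. They asked how often $O(d)$ equations in read-only storage must be downloaded into a limited working memory, and noted that even a nontrivial gap between limited and unlimited memory was open. We know of no subsequent result that gives such a gap.

In this paper we obtain the exact order. Let $\kappa$ bound the ratio of the largest to the smallest nonzero eigenvalue of $A^*A$. Theorem \ref{thm:main} shows that, for fixed $\kappa\ge144$ and $\ep\le1/100$ and for large $d$, a method with $S\le\eta(\kappa,\ep)d^2$ needs
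$$
K\ge c_0\,d\sqrt\kappa\,\log(1/\ep)
$$
row evaluations to reach relative error $\ep$ on a Gaussian system with at most $d$ equations. The constant $c_0$ is absolute. The Chebyshev iteration attains this cost with $O(d)$ stored numbers, whereas $d$ evaluations suffice if the matrix can be stored. Theorem \ref{thm:reg} deduces that order optimal regularization costs $\Omega(N(\rho/\delta)^{1/(2\nu+1)})$ evaluations. In the setting of \cite{JC}, adaptivity of any kind can therefore improve the worst-case bound of $\delta^{-1}$ epochs to $\delta^{-1/2}$, and no further. Our proof gives no useful rate for $\eta(\kappa,\ep)$, so the results concern fixed parameters and large dimension.

The proof tests the output against products of rank-one matrices formed from distinct rows. These correlate with $x^\dag$ in an explicit way, and we show that a method with limited memory cannot predict the long ones. Several tools are borrowed. Grouping variables by the time intervals in which they are read comes from lower bounds for branching programs \cite{Aj,BSSV,BRS}. The induction along a product resembles round elimination for pointer chasing \cite{NW}. We also use color coding \cite{AYZ} and a device of \cite{OOS} for extracting multilinear parts. The main new tool is Lemma \ref{lem:key}, which controls what a method can learn about the rows it chooses not to read. Its first step, a restriction to few rows, is related to cell sampling \cite{CKL}.

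Section \ref{sect2} introduces the hard system and the test vectors. Section \ref{sect3} treats adaptive reading of a nearly Gaussian matrix, and Section \ref{sect4} applies this along a product. The lower bounds are proved in Section \ref{sect5}.

\section{\bf Test vectors}\label{sect2}

Fix $\kappa\ge144$ and put $q=1-3/\sqrt\kappa\in[3/4,1)$ and $m=\lfloor q^2d\rfloor$. Let $B$ be an $m\times d$ matrix with independent $N(0,1/d)$ entries and rows $b_1,\dots,b_m$, and let $v=e_1$. We consider the system
\begin{equation}\label{hard}
\la v,x\ra=1,\qquad \la b_i,x\ra=0,\quad i\in[m]:=\{1,\dots,m\}.
\end{equation}
Its minimal norm solution is $x^\dag=Pv/\|Pv\|^2$, where $P$ is the orthogonal projection onto the null space of $B$. Limits refer to $d\to\infty$ with all other parameters fixed, and ``whp'' means with probability tending to one.

We use the following standard bound \cite[Theorem II.13]{DS}. The singular values of a $k\times d$ matrix with independent $N(0,1/d)$ entries, $k\le d$, differ from $1$ by at most $\sqrt{k/d}+t$ with probability at least $1-2e^{-dt^2/2}$. Thus $\|B\|$ has bounded moments of every order, and $\|B\|\le2$ whp. By rotational invariance, the singular values of the matrix of (\ref{hard}) are distributed as those of a Gaussian matrix whose first row has been normalized. Also $\|Pv\|^2\to1-q^2$ in probability. Hence
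\begin{equation}\label{spec}
\begin{gathered}
\text{whp the singular values of (\ref{hard}) lie in }[2/\sqrt\kappa,\,2],\\
\|x^\dag\|\to(1-q^2)^{-1/2}\ \text{ in probability.}
\end{gathered}
\end{equation}

Let $Z_i^\circ=b_ib_i^T-\Id/d$, and let $Z_i$ be the off-diagonal part of $b_ib_i^T$. For $r\ge1$ define
$$
w_r^\circ=\sum_{i_1,\dots,i_r\ \mathrm{distinct}}Z^\circ_{i_r}\cdots Z^\circ_{i_1}v,\qquad
w_r=\sum_{i_1,\dots,i_r\ \mathrm{distinct}}Z_{i_r}\cdots Z_{i_1}v.
$$

\begin{lemma}\label{lem:test}
The vectors $w_r^\circ$ are mutually orthogonal in $L^2$. Moreover $\la x^\dag,w_r^\circ\ra$ is deterministic, and
$$
\la x^\dag,w_r^\circ\ra\to(-q^2)^r,\qquad \EE\|w_r^\circ\|^2\to q^{2r},\qquad \EE\|w_r-w_r^\circ\|^2\to0.
$$
\end{lemma}

\begin{proof}
We have $Z_i^\circ x^\dag=-x^\dag/d$ and $\la x^\dag,v\ra=1$. Therefore
$$
\la x^\dag,w_r^\circ\ra=(-1)^rm(m-1)\cdots(m-r+1)d^{-r},
$$
which gives the first limit. Next expand $w_r^\circ$ as the sum of the terms
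$$
\Big(\prod_{j=1}^r(Z^\circ_{i_j})_{\alpha_j\alpha_{j-1}}\Big)e_{\alpha_r}
$$
over distinct $i_1,\dots,i_r$ and all walks $1=\alpha_0,\alpha_1,\dots,\alpha_r$ in $[d]$. The entries of $Z_i^\circ$ on and above the diagonal are centered and uncorrelated, with variance $d^{-2}$ off the diagonal and $2d^{-2}$ on it. The matrices for different $i$ are independent. Two terms are therefore orthogonal unless they have the same set of labelled edges $(i_j,\{\alpha_{j-1},\alpha_j\})$. This proves orthogonality for different $r$.

Each set of labelled edges arises from at most $r!$ terms. There are $O(d^{r-1})$ walks with a repeated vertex, so any collection of their terms has a sum of squared $L^2$ norm $O(m^rd^{r-1}d^{-2r})=O(1/d)$. This applies in particular to $w_r^\circ-w_r$. The terms of the remaining walks are mutually orthogonal, and their squared norms add up to $(1+o(1))m^rd^rd^{-2r}\to q^{2r}$.
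\end{proof}

We next decompose $w_r$ according to sets $E_1,\dots,E_T\subset[m]$, which will be the rows read in successive periods. Put $U_0=[m]$ and $U_t=[m]\setminus E_t$. A {\it pattern} is a sequence $k=(k_1,\dots,k_r)$ in $\{0,\dots,T\}$ whose nonzero entries are nondecreasing and include each of $1,\dots,T$. For a pattern let
$$
w[k]=\sum_{\substack{i_j\in U_{k_j},\ j=1,\dots,r\\ i_1,\dots,i_r\ \mathrm{distinct}}}Z_{i_r}\cdots Z_{i_1}v.
$$

\begin{lemma}\label{lem:dec}
There is an absolute constant $\beta_0\in(0,1/2)$ with the following property. For $T\ge1$ and $r\ge4T$ there are integers $c_k$, depending only on $r$, $T$ and the pattern $k$, such that whp
$$
\Big\|w_r-\sum_kc_kw[k]\Big\|\le4^{-r}
$$
simultaneously for all sets $E_1,\dots,E_T$ of size at most $\beta_0d$.
\end{lemma}

\begin{proof}
Let $\chi_t$ be the indicator of $E_t$. In the sum defining $w_r$, group the positions into $p=\lfloor r/2\rfloor$ consecutive pairs, with possibly one position left over. Go through the pairs in order with a counter $t$ that starts at $1$. As long as $t\le T$, split the current pair $(i,i')$ by inserting
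$$
1=\chi_t(i)\chi_t(i')+\big(1-\chi_t(i)\chi_t(i')\big).
$$
Call the first summand a {\it stay}, which leaves $t$ unchanged. Call the second an {\it advance}, which increases $t$ by one. This writes $w_r$ as a sum of at most $2^p$ terms.

Let $\bar\chi_t=1-\chi_t$. An advance equals $\bar\chi_t(i)+\bar\chi_t(i')-\bar\chi_t(i)\bar\chi_t(i')$, and a stay is one minus this. Hence the terms with $T$ advances add up to a combination $\sum_kc_kw[k]$ over patterns. Every other term has more than $p/2$ stays, because $p\ge2T$. It remains to bound such a term.

Put $h=\sqrt{\beta_0}+2\sqrt{\beta_0\log(e/\beta_0)}$, and assume $h\le1$. There are at most $(e/\beta_0)^{\beta_0d}$ sets $E$ with $|E|\le\beta_0d$. By the singular value bound, Gaussian concentration and a union bound, whp $\|B\|\le2$ and all these sets satisfy
\begin{equation}\label{rip}
\|B_EB_E^T-\Id\|\le3h,\qquad \max_{\alpha}\|B_Ee_\alpha\|\le h,
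\end{equation}
where $B_E$ consists of the rows in $E$. Fix such a $B$.

Let $\xi_i=2e^{\sqrt{-1}\,\phi_i}$, where the $\phi_i$ are independent with density $(1+\cos\phi)/(2\pi)$ on $[0,2\pi]$. Then $\EE\xi_i=1$ and $\EE\xi_i^l=0$ for $l\ge2$. So $\EE\prod_j\xi_{i_j}$ is the indicator that the $i_j$ are distinct. Write $Z(x)=\sum_ix_iZ_i$. Our term is then the expectation over $\xi$ of a product of matrices applied to $v$. The factor is $Z(\xi\chi_t)^2$ for a stay, $Z(\xi)^2-Z(\xi\chi_t)^2$ for an advance, and $Z(\xi)$ for a leftover position. Each $Z(\cdot)$ here has norm at most $4\|B\|^2\le16$.

For a stay put $X=\mathrm{diag}(\xi\chi_t)$. Then $Z(\xi\chi_t)=B^TXB-D$, where $D$ is diagonal and $\|D\|\le2h^2$ by (\ref{rip}). Subtracting $B^TX^2B$ from this factor does not change the expectation, since every monomial so added contains some $\xi_i^2$. The modified factor is
$$
B^TX(BB^T-\Id)XB-B^TXBD-DB^TXB+D^2,
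$$
and its norm is at most $100h$ by (\ref{rip}). The terms with fewer than $T$ advances thus have total norm at most $16(C\sqrt h)^p$ with an absolute constant $C$. This is at most $4^{-r}$ if $\beta_0$ is small enough.
\end{proof}

\section{\bf Adaptive reading of a nearly Gaussian matrix}\label{sect3}

Let $\Gamma$ denote the law of a matrix with independent $N(0,1/d)$ entries, of whichever size is needed. Talagrand's inequality \cite{T} states that a random matrix $Y$ with relative entropy $\mathrm{KL}(Y\|\Gamma)\le s$ can be coupled with $Y'\sim\Gamma$ so that
\begin{equation}\label{T2}
\EE\|Y-Y'\|_F^2\le2s/d.
\end{equation}
All couplings below are constructed with independent auxiliary random variables.

Let $\K$ be a $\sigma$-algebra, $z$ a random vector with $\K$-measurable index set, and $\varrho\ge0$ a $\K$-measurable number. With $W_2$ the quadratic Wasserstein distance, we put
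$$
\Delta(z\,|\,\K;\varrho)^2=\EE\,W_2^2\big(\mathrm{law}(z\,|\,\K),\,N(0,\varrho^2d^{-1}\Id)\big).
$$
The next lemma is the usual sequential coupling argument, see \cite{Ma}.

\begin{lemma}\label{lem:blocks}
Let $z=(z^1,\dots,z^L)$, where the blocks have $\K$-measurable index sets. Suppose that $\K_l\supset\K$ and that $z^{l'}$ is $\K_l$-measurable for $l'<l$. Then
$$
\Delta(z\,|\,\K;\varrho)^2\le\sum_l\Delta(z^l\,|\,\K_l;\varrho)^2.
$$
\end{lemma}

\begin{proof}
By convexity of $W_2^2$, replacing $\K_l$ with $\sigma(\K,z^1,\dots,z^{l-1})$ does not increase the right side. Conditionally on this $\sigma$-algebra, couple $z^l$ optimally with a Gaussian vector $g^l$. Given $\K$ and $g^1,\dots,g^{l-1}$, the vector $g^l$ still has this Gaussian law. Thus $(g^1,\dots,g^L)$ has the required product law given $\K$.
\end{proof}

Call a random vector $u$ {\it $C$-diffuse} if $\|u\|\le C$ and $\EE\exp(d\|P_Vu\|^2/C^2)\le2^{\dim V}$ for every subspace $V$, where $P_V$ is the orthogonal projection. By Jensen's inequality, every event $\Omega$ of probability $p>0$ then satisfies
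\begin{equation}\label{diff}
\EE\big[\|P_Vu\|^2\,\big|\,\Omega\big]\le C^2d^{-1}\big(\dim V+\log(1/p)\big).
\end{equation}
In particular $\EE[uu^T]\preceq C^2d^{-1}\Id$.

Let $\Xi$ be a random element and $Y$ a random matrix. A set $I=I(\Xi,Y)$ of row indices is a {\it stopping set} if changing the rows of $Y$ that belong to $I(\Xi,Y)$ never changes $I$. The set of rows left unread by an adaptive procedure is an example.

The next lemma says that the unread rows act on a diffuse vector as fresh Gaussian rows would. The difficulty is that the choice of $I$ may depend on $u$, and the rows already read may give information about the others.

\begin{lemma}\label{lem:key}
For $C\ge1$ and $\theta>0$ there are $\eta>0$ and $d_0$ such that the following holds for $d\ge d_0$. Let $Y$ have at most $d$ rows and $d$ columns, and let $\mathrm{KL}(Y\|\Gamma)\le\eta d^2$. Let $\Xi$ be independent of $Y$, let $u=u(\Xi)$ be $C$-diffuse, and let $I$ be a stopping set. Then
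$$
\Delta\big(Y_Iu\,\big|\,\sigma(\Xi,I,Y_{I^c});\,\|u\|\big)^2\le\theta.
$$
\end{lemma}

\begin{proof}
We write $\varrho=\|u\|$, and $C_1$ denotes constants depending only on $C$. Let $\beta\in(0,1)$ be chosen later. For large $d$, split the row indices into at most $3/\beta$ fixed sets $\Lambda$ with $|\Lambda|\le\beta d$. Each $I\cap\Lambda$ is a stopping set. Together with $\Xi$ and the rows outside it, it determines $I$. By Lemma \ref{lem:blocks} it therefore suffices to prove the bound $\theta\beta/3$ when $I\subset\Lambda$.

{\it Step 1: Conditional independence.} Let $\C=\sigma(I,Y_{I^c})$. The event $\{I=I_0\}$ depends only on $\Xi$ and $Y_{I_0^c}$. Hence $\Xi$ and $Y_I$ are independent given $\C$. The conditional law of $\Xi$ is its original law restricted to an event of probability $p$, where $p$ is $\PP(I=I_0\,|\,Y)$ evaluated at $I_0=I$. Thus
$$
\EE\log(1/p)=H(I\,|\,Y)\le\beta d,
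$$
where $H$ is the Shannon entropy. If $Y$ had the law $\Gamma$, then for each fixed value of $\Xi$ the conditional law of $Y_I$ given $(I,Y_{I^c})$ would again be $\Gamma$. The chain rule for relative entropy therefore gives
\begin{equation}\label{KLI}
\EE\,\mathrm{KL}\big(\mathrm{law}(Y_I\,|\,\C)\,\|\,\Gamma\big)\le\eta d^2.
\end{equation}

{\it Step 2: $Y_Iu$ is close to a shifted Gaussian vector.} Let $V$ be spanned by the $\lfloor\beta d\rfloor$ leading eigenvectors of $\EE[uu^T|\C]$, or let it be the whole space if there are fewer. This matrix has trace at most $C^2$, so its eigenvalues on $V^\perp$ are at most $C^2/(\beta d)$. By (\ref{diff}) and Step 1,
$$
\EE\|P_Vu\|^2\le2C^2\beta.
$$
Apply (\ref{T2}) to $Y_IP_{V^\perp}$ conditionally on $\C$ and $Y_IP_V$, and complete the resulting matrix by independent Gaussian entries on $V$. By (\ref{KLI}) and the chain rule, we obtain a matrix $Y'$ with
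$$
\EE\|(Y_I-Y')P_{V^\perp}\|_F^2\le2\eta d.
$$
Given $\C$, it has the law $\Gamma$ and is independent of $Y_IP_V$, and the pair $(Y_I,Y')$ is independent of $\Xi$. Put $\mu=Y_IP_Vu$. Then
\begin{equation}\label{shift}
Y_Iu=\mu+\varrho g/\sqrt d+e',\qquad e'=(Y_I-Y')P_{V^\perp}u-Y'P_Vu.
\end{equation}
Here $\varrho g/\sqrt d=Y'u$, and $g$ is standard normal given $\Xi$, $\C$ and $\mu$. The preceding bounds yield
$$
\EE\|e'\|^2\le C_1(\eta/\beta+\beta^2).
$$
The quantity to be estimated is at most $\EE\|\mu+e'\|^2$, so it remains to bound $\mu$.

{\it Step 3: The shift is small.} A shift of the coordinates in $I$ would create more large coordinates than the whole vector $Y_\Lambda u$ has. To make this precise, apply (\ref{T2}) to $Y$ itself, independently of $\Xi$. Since $\EE[uu^T]\preceq C^2d^{-1}\Id$, we get
$$
Y_\Lambda u=\varrho g'/\sqrt d+e'',\qquad \EE\|e''\|^2\le2C^2\eta,
$$
with $g'$ standard normal on $\Lambda$. Comparison with (\ref{shift}) gives
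\begin{equation}\label{comp}
\sqrt d\,\mu_i+\varrho g_i=\varrho g_i'+\sqrt d\,e_i\quad(i\in I),\qquad
\EE\|e\|^2\le C_1(\eta/\beta+\beta^2).
\end{equation}
For $a,b>0$ let $\N=\{i\in I:\sqrt d\,|\mu_i|>2a\}$. Suppose that $i\in\N$, $g_i\,\mathrm{sign}(\mu_i)\ge b$ and $\sqrt d\,|e_i|\le a$. Then (\ref{comp}) gives $\varrho|g_i'|>\varrho b+a$, and so $|g_i'|>b+a/C$. Let $\Phi$ be the upper tail of the standard normal law. Counting such indices and taking expectations, we find
$$
\Phi(b)\,\EE|\N|\le2\beta d\,\Phi(b+a/C)+d\,\EE\|e\|^2/a^2.
$$
Since $\Phi(b+a/C)\le e^{-ab/C}\Phi(b)$, it follows that
\begin{equation}\label{count}
\frac{\EE|\N|}{\beta d}\le2e^{-ab/C}+\frac{C_1(\eta/\beta^2+\beta)}{a^2\Phi(b)}.
\end{equation}
On $\N$ we use $\mu_i^2\le3C^2(g_i^2+g_i'^2)/d+3e_i^2$, the Cauchy--Schwarz inequality and the Gaussian fourth moment. Off $\N$ we use $\mu_i^2\le4a^2/d$. This gives
$$
\frac{\EE\|\mu+e'\|^2}{\beta}\le C_1\left(a^2+\Big(\frac{\EE|\N|}{\beta d}\Big)^{1/2}+\frac{\eta}{\beta^2}+\beta\right).
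$$
Choose $a$ small, then $b$ large, then $\beta$ small, and finally $\eta$ small. By (\ref{count}) the right side is then at most $\theta/3$.
\end{proof}

\section{\bf Unpredictability of long products}\label{sect4}

In this section we fix $T\ge1$ and consider a sequence of deterministic methods (\ref{model}) applied to (\ref{hard}), with $d\to\infty$, $S=o(d^2)$ and $K=T\ell$, where $\ell=\lfloor\beta_0d\rfloor$. We divide the steps into $T$ {\it periods} of length $\ell$. Let $E_t$ be the set of rows of $B$ read during period $t$. The sets $U_t$ and the vectors $w[k]$ of Section \ref{sect2} are formed with these random sets.

For $L$ a power of two, cut each period into $L$ {\it intervals} at its steps $\lfloor l\ell/L\rfloor$, $0<l<L$. Choose powers of two $L_d\to\infty$ with $L_dS=o(d^2)$. The {\it transcript} $\Pi_t$ consists of all indices $i_n$ used in the first $t$ periods and of the states at the ends of their intervals for $L=L_d$. The transcript $\Pi_0$ is empty. The output is a function of $\Pi_T$, and
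\begin{equation}\label{ent}
H(\Pi_T)\le TL_dS+T\ell\log(m+1)=o(d^2).
\end{equation}
For every power of two $L\le L_d$ the transcript has the following product property.

\begin{enumerate}[leftmargin=1cm]
\item[(P)] Given $\Pi_t=\pi$, the law of $B$ is $\Gamma$ conditioned on an intersection of events, one for each of the $tL$ intervals. Each event depends only on the rows read in its interval.
\end{enumerate}
Indeed, $\pi$ specifies the initial state of each interval. The corresponding event is that the method, started from this state, reproduces the indices and states that $\pi$ records for the interval.

\begin{proposition}\label{prop:unp}
Let $f$ be a function of $\Pi_T$ with $\|f\|$ bounded by a constant. Then $\EE|\la f,w[k]\ra|\to0$ for every fixed pattern $k$.
\end{proposition}

\begin{proof}
{\it Step 1: Reduction to disjoint blocks.} Split $[m]$ into classes $C_1,\dots,C_r$ by giving each index an independent uniform color. Let $J_1,\dots,J_r$ be independent uniform random subsets of $[d]$. Write $P_J$ for a coordinate projection, and define
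$$
R_j=U_{k_j}\cap C_j,\qquad u_0=v,\qquad z_j=P_{R_j}BP_{J_j}u_{j-1},\qquad u_j=P_{J_j^c}B^Tz_j.
$$
The event that $i_j\in C_j$ for all $j$ has probability $r^{-r}$ if the $i_j$ are distinct, and is impossible otherwise. The average of $P_{J_j^c}b_ib_i^TP_{J_j}$ over $J_j$ is $Z_i/4$. Hence $w[k]$ is $(4r)^r$ times the average of $u_r$ over the sets $C_j$ and $J_j$. By taking the worst choice for each $d$, it suffices to prove $\EE|\la f,u_r\ra|\to0$ for an arbitrary deterministic sequence of these sets. We fix such a sequence.

The norms of all vectors and matrices below have bounded moments of every order. Convergence to zero in probability therefore implies convergence in $L^2$, and events of vanishing probability contribute $o(1)$.

Let $t_j=\max\{k_1,\dots,k_j\}$, so that $t_r=T$. The set $R_j$ is determined by $\Pi_{t_j}$. By the definition of a pattern, either $t_{j+1}=t_j$, or $t_{j+1}=t_j+1$ and no row of $R_{j+1}$ is read in period $t_j+1$. Put $\varrho_j=\|P_{J_j}u_{j-1}\|$. This number depends only on $\Pi_{t_j}$ and the rows in $C_1\cup\dots\cup C_{j-1}$. For a $\Pi_{t_j}$-measurable set $I\subset R_j$, let $\K_j(I)$ be generated by $\Pi_{t_j}$ and the entries of $B$ outside $I\times J_j$. We prove by induction on $j$ that
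\begin{equation}\label{ind}
\Delta\big(z_j|_I\,\big|\,\K_j(I);\varrho_j\big)\to0\quad\text{for every sequence of such sets }I.
\end{equation}
For $j=1$ the left side is zero. Indeed, the rows in $R_1$ have not been read in the first $t_1$ periods, so they are still Gaussian by (P).

Assume (\ref{ind}) for some $j<r$. Write $t=t_j$, and let $I\subset R_{j+1}$ be $\Pi_{t_{j+1}}$-measurable. Put
$$
M=P_{J_{j+1}\setminus J_j}B^TP_{R_j},\qquad x=Mz_j.
$$
Then $z_{j+1}=P_{R_{j+1}}Bx$ and $\varrho_{j+1}=\|x\|$.

{\it Step 2: Separating the rows by their reading times.} Fix a power of two $L$. The {\it type} of a row is the set of those intervals, among the $tL$ intervals of the first $t$ periods, in which it is read. There are at most $2^{TL}$ types. For a type $\tau$, let $G_\tau$ be the set of rows in $C_{j+1}$ of type $\tau$. Let $F_\tau$ be the set of all rows read in some interval of $\tau$. Both sets are determined by $\Pi_t$.

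Fix $\tau$, and let $X$ and $Y$ be the submatrices of $B$ indexed by
$$
(R_j\setminus F_\tau)\times J_j\qquad\text{and}\qquad G_\tau\times J_{j+1},
$$
respectively. Let $\G$ be generated by $\Pi_t$ and all other entries of $B$. No interval reads both a row of $G_\tau$ and a row of $R_j\setminus F_\tau$. By (P), the blocks $X$ and $Y$ are independent given $\G$. Given $\Pi_t=\pi$, the relative entropy of $B$ with respect to $\Gamma$ is $\log(1/\PP(\Pi_t=\pi))$. The chain rule and (\ref{ent}) thus give
\begin{equation}\label{KLY}
\EE\,\mathrm{KL}\big(\mathrm{law}(Y\,|\,\G)\,\|\,\Gamma\big)=o(d^2).
\end{equation}

The matrix $M$ and the number $\varrho_j$ are $\G$-measurable, and $z_j$ is determined by $\G$ and $X$. Apply (\ref{ind}) to the set $R_j\setminus F_\tau$. Since $X$ and $Y$ are independent given $\G$, the conditioning on $Y$ in (\ref{ind}) can be dropped. We obtain a vector $g$ with conditional law $N(0,\varrho_j^2d^{-1}\Id)$ on $R_j\setminus F_\tau$ given $\G$, such that
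$$
\EE\|P_{R_j\setminus F_\tau}z_j-g\|^2\to0.
$$
It is a function of $\G$ and $\Xi$, where $\Xi$ consists of $X$ and an auxiliary random variable. Put $C=2\cdot4^r$ and
$$
u=Mg\cdot\mathbf 1\{\|g\|\le2\varrho_j,\ \varrho_j\|M\|\le C/2\}.
$$
The indicator equals one whp. Given $\G$, the variable $d\|P_Vu\|^2/C^2$ is stochastically dominated by $\chi^2_{\dim V}/4$, so $u$ is $C$-diffuse. Moreover
\begin{equation}\label{xu}
x-u=MP_{F_\tau}z_j+o(1)\quad\text{in }L^2.
\end{equation}

{\it Step 3: Applying Lemma \ref{lem:key}.} Given $\G$, the set $I_\tau=I\cap G_\tau$ is a stopping set for $(\Xi,Y)$. If $t_{j+1}=t$, it is constant. Otherwise it is determined by running period $t+1$ from the state recorded in $\Pi_t$. This run reads no row of $I_\tau$, so changing these rows changes neither $\Pi_{t+1}$ nor $I_\tau$.

Let $\K_\tau$ be generated by $\G$, $\Xi$, $I_\tau$ and the rows of $Y$ outside $I_\tau$. The same observation shows that $\K_\tau\supset\K_{j+1}(I)$. The restriction of $z_{j+1}$ to $I\setminus I_\tau$ is also $\K_\tau$-measurable. By (\ref{KLY}) and Markov's inequality, for each $\eta>0$ the entropy hypothesis of Lemma \ref{lem:key} holds conditionally on $\G$ whp. Therefore
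$$
\Delta(Y_{I_\tau}u\,|\,\K_\tau;\|u\|)\to0.
$$
We now replace $u$ by $x$, using (\ref{xu}) and the triangle inequality for $W_2$, and sum over $\tau$ by Lemma \ref{lem:blocks}. The number of types is bounded, so
\begin{equation}\label{sumtau}
\begin{aligned}
&\Delta\big(z_{j+1}|_I\,\big|\,\K_{j+1}(I);\varrho_{j+1}\big)^2\\
&\qquad\le o(1)+3\,\EE\sum_\tau\Big(\|P_{G_\tau}BMP_{F_\tau}z_j\|^2+\frac{|G_\tau|}{d}\|MP_{F_\tau}z_j\|^2\Big).
\end{aligned}
\end{equation}

{\it Step 4: Few pairs of rows are read together.} Apply (\ref{ind}) to the whole set $R_j$. Up to $o(1)$, it allows us to replace $z_j$ in (\ref{sumtau}) by a vector with conditional law $N(0,\varrho_j^2d^{-1}\Id)$ given $\K_j(R_j)$. The matrices multiplying $z_j$ in (\ref{sumtau}) are $\K_j(R_j)$-measurable.

Let $\M$ be the set of pairs $(i,l)\in C_{j+1}\times C_j$ that are read in a common interval during the first $t$ periods. Put $H_{il}=\sum_{\alpha\in J_{j+1}\setminus J_j}B_{i\alpha}B_{l\alpha}$. The expectation in (\ref{sumtau}) is then at most
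$$
o(1)+\EE\Big[\frac{\varrho_j^2}{d}\sum_{(i,l)\in\M}\Big(H_{il}^2+\frac{\|B\|^2}{d}\Big)\Big].
$$
For large $d$ an interval has at most $d/L$ steps, so $|\M|\le Td^2/L$. Also $\EE H_{il}^4\le9/d^2$ for $i\ne l$. By the Cauchy--Schwarz inequality, the last expectation is at most $C'(\sqrt{T/L}+T/L)$, with $C'$ independent of $L$ and $d$. The left side of (\ref{sumtau}) does not depend on $L$. Letting $d\to\infty$ and then $L\to\infty$ proves (\ref{ind}) for $j+1$.

Finally, $\la f,u_r\ra=\la P_{R_r}BP_{J_r^c}f,z_r\ra$. Since $t_r=T$, the first vector on the right is $\K_r(R_r)$-measurable. By (\ref{ind}), $z_r$ is within $o(1)$ of a vector with conditional law $N(0,\varrho_r^2d^{-1}\Id)$. Hence $\EE|\la f,u_r\ra|\to0$.
\end{proof}

\section{\bf Lower bounds}\label{sect5}

We can now prove the main result. Recall from (\ref{spec}) that the system (\ref{hard}) has condition number at most $\kappa$ whp.

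\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. For every $\kappa\ge144$ and $0<\ep\le1/100$ there are $\eta>0$ and $d_0$ such that, for $d\ge d_0$, every row-action method (\ref{model}) with
$$
S\le\eta d^2\qquad\text{and}\qquad K\le c_0\,d\sqrt\kappa\,\log(1/\ep),
$$
applied to the random system (\ref{hard}) with exact data, satisfies
$$
\PP\big(\|\hat x-x^\dag\|\le\ep\|x^\dag\|\big)\le1/4.
$$
\end{theorem}

\begin{proof}
Put $c_0=\beta_0/128$ and $T=\lfloor\sqrt\kappa\log(1/\ep)/32\rfloor\ge1$. Then $K\le T\lfloor\beta_0d\rfloor$ for large $d$. Since $\log(1/q)\le4/\sqrt\kappa$, we also have
\begin{equation}\label{qT}
q^{4T}/9\ge\sqrt\ep/9>\ep.
\end{equation}
Suppose that the assertion fails. Then there is a sequence of methods with $d\to\infty$, $S=o(d^2)$ and success probability larger than $1/4$. By fixing a best seed and adding idle steps, we may assume that they are as in Section \ref{sect4}.

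Put $a=(1-q^2)^{-1/2}$, and let $f$ be the projection of $\hat x$ onto the ball of radius $2a$ about the origin. By (\ref{spec}), whp $\|f-x^\dag\|\le\|\hat x-x^\dag\|$. Let $r_0=4T$, choose $r_1$ with $q^{2(r_1-r_0+1)}\le1/2$, and put
$$
\Psi=\sum_{r=r_0}^{r_1}(-1)^rw_r^\circ,\qquad \Sigma=\sum_{r=r_0}^{r_1}q^{2r}\ge\frac12a^2q^{2r_0}.
$$
By Lemma \ref{lem:test}, $\la x^\dag,\Psi\ra\to\Sigma$ and $\EE\|\Psi\|^2\to\Sigma$. Lemmas \ref{lem:test} and \ref{lem:dec} and Proposition \ref{prop:unp} give
$$
|\la f,\Psi\ra|\le2a\sum_{r\ge r_0}4^{-r}+o(1)=\frac83\,a\,4^{-r_0}+o(1)
$$
in probability. Because $a\ge1$ and $(4q^2)^{r_0}\ge16$, the constant on the right is at most $\Sigma/3$. Hence whp $\la x^\dag-f,\Psi\ra\ge\Sigma/2$.

By Markov's inequality, $\|\Psi\|^2\le8\Sigma$ with probability at least $7/8-o(1)$. With probability at least $7/8-o(1)$ we therefore have
$$
\|\hat x-x^\dag\|\ge\sqrt{\Sigma/32}\ge a\,q^{4T}/8\ge\|x^\dag\|\,q^{4T}/9.
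$$
In view of (\ref{qT}), this contradicts the assumed success probability.
\end{proof}

\begin{remark}\label{rem:sharp}
The Chebyshev iteration for the normal equation reaches relative error $\ep$ in $O(\sqrt\kappa\log(1/\ep))$ sweeps and stores $O(d)$ numbers. For fixed $\kappa$ and $\ep$ the number of sweeps does not depend on $d$, so $O(\log d)$ bits per number suffice for (\ref{hard}). The order in Theorem \ref{thm:main} is therefore exact. With $O(d^2\log d)$ bits the rounded matrix can be stored, and one sweep suffices.
\end{remark}

\begin{remark}
The gap between limited and unlimited memory also occurs for least squares problems of full column rank. Append to (\ref{hard}) the $d$ equations $\lambda x_\alpha=0$ with $\lambda^2=\ep/\kappa$. By (\ref{spec}), whp the least squares solution lies within $\ep\|x^\dag\|/4$ of $x^\dag$, and its norm is at most $\|x^\dag\|$. The lower bound thus applies to computing it with relative error $\ep/2$. This problem has at most $2d$ equations, and whp its condition number is at most $5\kappa/\ep$.
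\end{remark}

We now return to regularization. The method in the next theorem may know $\nu$, $\rho$ and $\delta$.

\begin{theorem}\label{thm:reg}
Let $\nu>0$ and $C_*\ge1$. There is $c_1=c_1(\nu,C_*)>0$ such that, whenever $\delta/\rho$ is sufficiently small, there are $\eta>0$ and $N_0$ with the following property. Let $N\ge N_0$, and suppose that a row-action method with $S\le\eta N^2$ satisfies
$$
\big(\EE\|\hat x-x^\dag\|^2\big)^{1/2}\le C_*\rho^{1/(2\nu+1)}\delta^{2\nu/(2\nu+1)}
$$
for all $N\times N$ systems with $\|A\|\le1$ and (\ref{sc}), and all data with $\|y^\delta-y\|\le\delta$. Then
$$
K\ge c_1N(\rho/\delta)^{1/(2\nu+1)}.
$$
\end{theorem}

\begin{proof}
Let $d=N$ and $\kappa=(400C_*)^{-1/\nu}(\rho/\delta)^{2/(2\nu+1)}$. This is at least $144$ for small $\delta/\rho$. Divide the rows of (\ref{hard}) by $2$, and append zero equations to obtain a square system. Multiply the data by a deterministic constant so that $\|x^\dag\|\to\frac34\rho\kappa^{-\nu}$ in probability. By (\ref{spec}), whp the nonzero singular values lie in $[\kappa^{-1/2},1]$ and
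$$
\rho\kappa^{-\nu}/2\le\|x^\dag\|\le\rho\kappa^{-\nu}.
$$
Since $x^\dag$ lies in the range of $A^*$, condition (\ref{sc}) then holds.

Run the method with $y^\delta=y$. By Markov's inequality, with probability at least $3/4-o(1)$ its error is at most
$$
2C_*\rho^{1/(2\nu+1)}\delta^{2\nu/(2\nu+1)}=\rho\kappa^{-\nu}/200\le\|x^\dag\|/100.
$$
Undoing the scaling gives a method for (\ref{hard}) with the same memory and cost. Theorem \ref{thm:main} with $\ep=1/100$ yields $K\ge c_0N\sqrt\kappa$.
\end{proof}

Semi-iterative methods of sufficiently high qualification attain the optimal order in $O((\rho/\delta)^{1/(2\nu+1)})$ sweeps with $O(N)$ stored numbers, see \cite[Chapter 6]{EHN} and \cite{H}. So Theorem \ref{thm:reg} is sharp for every $\nu>0$, provided $C_*$ is large enough.

\section{\bf Conclusion}

We have determined, up to a constant factor, the number of row evaluations needed to solve a large linear system with subquadratic memory, and with it the cost of order optimal regularization. The lower bound covers every choice of step sizes, variance reduction and adaptive sampling. It holds on Gaussian matrices, so the advantage of stochastic methods over the conjugate gradient method, where it occurs, has to come from special structure of the operator. The following questions remain open.

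\begin{enumerate}[leftmargin=0.8cm]
\item[$\bullet$] How fast may $\kappa$ and $1/\ep$ grow with $d$? Our argument is asymptotic. The known bounds for decision problems on general branching programs exceed the input length only by logarithmic factors \cite{BSSV}, so polynomial growth is likely to need new ideas.

\item[$\bullet$] Does the bound hold when single entries of $A$ may be read adaptively? The list of positions read is then too long for (\ref{ent}).

\item[$\bullet$] What is the corresponding complexity for operators with a prescribed decay of the singular values?
\end{enumerate}

\end{document}
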